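\documentclass[11pt]{article}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{inner}{Theorem}
\newenvironment{restated}[1]{\renewcommand\theinner{#1}\inner}{\endinner}
\numberwithin{equation}{section}
\newcommand{\res}[2]{\left(\frac{#1}{#2}\right)}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ff}{\mathfrak f}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title{Quartic Gauss sums at primes and at products of two primes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The quartic form of Patterson's conjecture predicts that normalized quartic Gauss sums, added over the Gaussian primes of norm about $X$, have a bias of order $X^{3/4}/\log X$. We prove an upper bound of exactly this order for smoothed sums. For products of two primes, with logarithmic weights, we prove the predicted asymptotic formula, including its constant. The results are unconditional. The proof uses two Kubota functional equations, one in each variable of the convolution $\mu*\log$, and a quadratic large sieve over $\Z[i]$ with no $\varepsilon$ or logarithmic loss. The asymptotic formula at primes remains open.
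\end{abstract}

\tableofcontents

\bigskip\noindent\textbf{Index of Notation}\\
$a,b,c,d,m,n,q,r$: Gaussian integers, primary unless stated otherwise\\
$p$: primary prime\\
$\fa,\fm$: nonzero ideals of $\Z[i]$\\
$Nc=|c|^2$: norm; $c\sim A$ means $A<Nc\le 2A$\\
$\sigma$: completely multiplicative function with $\sigma(p)=Np+1$\\
$\zeta_{\Q(i)}$: Dedekind zeta function\\
$g(\nu,c)$, $g(c)$: normalized quartic Gauss sums\\
$\epsilon(a,b)$: sign in the quartic reciprocity law\\
$\Psi$, $\ell$, $\ff$: twist, its frequency, and the fixed modulus\\
$\psi(w,\nu,\Psi)$, $\rho(\Psi)$: Kubota series, and its residue at $w=3/4$ when $\nu=1$\\
$\widetilde W(s)=\int_0^\infty W(t)t^{s-1}\,dt$: Mellin transform

\section{Introduction}

\subsection{Background}

The argument of a quadratic Gauss sum is determined by a congruence condition on its modulus. Gauss sums of higher order behave very differently. Heath-Brown and Patterson \cite{HBP} showed that normalized cubic Gauss sums at primes are equidistributed on the unit circle, and Patterson \cite{P2} extended this to all orders. A bias is nevertheless expected in a lower order term, because the Dirichlet series of Gauss sums of order $n$ has a pole at $\frac12+\frac1n$. Patterson \cite{P1} conjectured that in the cubic case the sum over primes up to $X$ is asymptotic to a constant times $X^{5/6}/\log X$. Heath-Brown \cite{HB2} proved the bound $O(X^{5/6+\varepsilon})$. Dunn and Radziwi\l\l\ \cite{DR} proved the asymptotic formula under the generalized Riemann hypothesis, and an unconditional proof is given in \cite{O1}.

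For quartic sums the expected order is $X^{3/4}/\log X$. A precise conjecture is stated by David, Dunn, Hamieh and Lin \cite[Conjecture 1.2]{DDHL}, who prove the bound $O(X^{5/6+\varepsilon})$ for smoothed sums. This is the best bound that we have found in the literature. A variant of their conjecture is used in \cite{DDFW} to study analytic ranks of the curves $y^2=x^3-dx$, and the problem over $\mathbb F_q[t]$ is studied in \cite{Ma}.

We prove the upper bound of the conjectured order, with the correct power of the logarithm. We also determine the bias for products of two primes. We do not obtain the conjectured asymptotic formula at primes, since there our main term and error term have the same size.

\subsection{Quartic Gauss Sums and Kubota Series}

A Gaussian integer is \emph{primary} if it is congruent to $1$ modulo $(1+i)^3$. Every odd ideal has a unique primary generator. For $c$ primary, let
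\[
g(\nu,c)=Nc^{-1/2}\sum_{x\bmod c}\res{x}{c}_4 e^{2\pi i\operatorname{Tr}(\nu x/c)},\qquad g(c)=g(1,c).
\]
Then $|g(c)|=1$ if $c$ is squarefree, and $g(c)=0$ otherwise.

Fix a nonzero ideal $\ff$ divisible by $4$. Except in Section \ref{SectionSieve}, sums over Gaussian integers run over primary elements coprime to $\ff$. A \emph{twist of frequency $\ell\in\Z$} is a function on these elements of the form
\[
\Psi(c)=\eta(c)(c/|c|)^\ell,
\]
where $\eta$ is a Dirichlet character modulo a power of $\ff$. The basic case is $\ff=(4)$ and $\Psi=1$. Other twists detect arithmetic progressions and the argument of $c$. The Kubota series is
\[
\psi(w,\nu,\Psi)=\sum_c\Psi(c)g(\nu,c)Nc^{-w}\qquad(\Re w>1).
\]
It continues meromorphically, and we let $\rho(\Psi)$ be the residue of $\psi(w,1,\Psi)$ at $w=3/4$. This residue vanishes unless $\Psi^4=1$. The residues are combinations of Fourier coefficients of the biquadratic theta series, which are studied in \cite{Su,EP}. Our arguments do not depend on their values.

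Let $W$ be a smooth function with compact support in $(0,\infty)$. A contour shift gives
\[
\sum_c\Psi(c)g(c)W(Nc/X)=\rho(\Psi)\widetilde W(\tfrac34)X^{3/4}+O(X^{1/2}).
\]
The number of squarefree $c$ with $Nc\le X$ is asymptotic to $\delta X$, where
\[
\delta=\frac{\pi}{4\zeta_{\Q(i)}(2)}\prod_{\mathfrak p\mid\ff}\frac{N\mathfrak p}{N\mathfrak p+1}.
\]
Thus $\Psi(c)g(c)$ has mean value $\rho(\Psi)\delta^{-1}Nc^{-1/4}$ on squarefree integers. For twists of frequency $0$, Patterson's heuristic is that it has the same mean value on primes, so that
\begin{equation}\label{Conjecture}
\sum_c\Lambda(c)\Psi(c)g(c)W(Nc/X)\overset{?}{=}\frac{\rho(\Psi)}{\delta}\widetilde W(\tfrac34)X^{3/4}+o(X^{3/4}).
\end{equation}

\subsection{Outline and Main Results}

Our main results are the following. Throughout, $X\ge2$, and implied constants may depend on $\ff$, $\Psi$ and $W$.

\begin{restated}{\ref{TheoremPrimes}}
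For every twist $\Psi$,
\[
\sum_p\Psi(p)g(p)W(Np/X)\ll\frac{X^{3/4}}{\log X}.
\]
\end{restated}

\begin{restated}{\ref{TheoremTwoPrimes}}
For every twist $\Psi$ of frequency $0$,
\[
\sum_{p_1,p_2}\Psi(p_1p_2)g(p_1p_2)\log Np_1\log Np_2\;W\Bigl(\frac{N(p_1p_2)}{X}\Bigr)
=\frac{\rho(\Psi)}{\delta}\widetilde W(\tfrac34)X^{3/4}\log X+O(X^{3/4}).
\]
\end{restated}

Both follow from Theorem \ref{TheoremMain}, which evaluates
\[
\sum_{a,b}\mu(a)\Psi(ab)g(ab)\Bigl(\log\frac{Nb}{Na}\Bigr)^kW\Bigl(\frac{N(ab)}X\Bigr)
\]
with error $O_k(X^{3/4})$ for every $k\ge1$.

In Section \ref{SectionGauss} we collect identities for Gauss sums. As a function of $b$, the quantity $g(ab)$ is a Gauss sum times a quadratic character. The classical formula for $g(c)^2$ shows that $\mu(a)g(ab)$ has the same form as a function of $a$. So there is a Kubota functional equation in each variable, and the longer of the two sums can always be shortened. The two reflections generate an infinite dihedral group, and both fix the range $Na\asymp Nb$. A Gauss sum identity is also used to absorb the M\"obius function in the work on zero-free half-planes in \cite{O2,Ji}.

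In Section \ref{SectionSieve} we prove the estimate that controls the fixed range.

\begin{restated}{\ref{TheoremSieve}}
For $A,B\ge\frac12$ and complex numbers $\beta_b$, with both sums over squarefree primary elements,
\[
\sum_{a\sim A}\Bigl|\sum_{b\sim B}\beta_b\res ab_2\Bigr|^2\ll(A+B)\sum_{b\sim B}|\beta_b|^2.
\]
\end{restated}

With an extra factor $(AB)^\varepsilon$, this is due to Heath-Brown \cite{HB1} over $\Q$ and to Goldmakher and Louvel \cite{GL} over number fields. That factor would swamp our main terms. It was recently removed over $\Q$ in \cite{QLS}. We take from that paper the idea of using a $(-1)$-eigenfunction of the Fourier transform, summed with weights over square dilations, together with a Gaussian factor in the logarithm of the modulus. We give a complete proof over $\Z[i]$, including the construction of the eigenfunction.

In Section \ref{SectionKubota} we combine this inequality with the functional equation to evaluate the sum of $\Psi(n)g(n)$ over multiples of $a$, with total error $O((AX)^{1/2})$ for $a\sim A$. Section \ref{SectionMain} deduces the main results. The errors form a geometric series dominated by $A\asymp X^{1/2}$, where the weight $(\log (Nb/Na))^k$ is bounded. The error term therefore has no logarithms, whereas the main term has $k-1$ of them. A lossless bound in a self-dual range plays a similar role in Li's work on quadratic twists \cite{Li}.

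\subsection{Further Questions}

\begin{enumerate}
\item \emph{Prove \eqref{Conjecture}.} The obstacle is the smoothed sum of $\mu(a)g(ab)$ over $Na\asymp Nb\asymp X^{1/2}$. Neither functional equation shortens it, and one would need to evaluate it with error $o(X^{3/4})$. By \eqref{ThreePrimes} below, \eqref{Conjecture} is equivalent to its analogue for products of three primes.
\item \emph{Remove the smoothing.} Our error terms depend on many derivatives of $W$. A sharp cutoff would require much better control of Kubota series at large height.
\end{enumerate}

\section{Identities for Gauss Sums}\label{SectionGauss}

\subsection{Reciprocity and the M\"obius Function}

Let $\epsilon(a,b)=(-1)^{(Na-1)(Nb-1)/16}$. This is symmetric, is multiplicative in each variable, and depends only on $a$ and $b$ modulo $4$. We have $\epsilon(a,a)=\res{-1}a_4$. Quartic reciprocity states that $\res ab_4=\epsilon(a,b)\res ba_4$, and hence $\res ab_2=\res ba_2$. By the Chinese remainder theorem and a change of variables,
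\begin{equation}\label{TwistedMult}
g(\nu,bc)=\epsilon(b,c)\res bc_2g(\nu,b)g(\nu,c),\qquad
g(b\nu,c)=\overline{\res bc_4}\,g(\nu,c)\qquad\text{if }(b,c)=1.
\end{equation}
For a twist $\Psi$ of frequency $\ell$, let $\Psi^*(c)=\overline{\Psi(c)}\,\bar c/|c|$. This is a twist of frequency $-\ell-1$.

\begin{lemma}\label{LemmaMobius}
We have $g(c)^2=\mu(c)c/|c|$. Consequently $\mu(c)\Psi(c)g(c)=\overline{\Psi^*(c)g(c)}$.
\end{lemma}

\begin{proof}
By \eqref{TwistedMult} the function $g^2$ is multiplicative, so we may assume that $c=p$ is prime.

Suppose that $p=x+iy$ has prime norm $P$. Let $\chi=\res{\cdot}p_4$, regarded as a character modulo $P$, and let $\tau(\chi)$ be its usual Gauss sum. Then $|p|g(p)=\bar\chi(2x)\tau(\chi)$. The evaluation of the Jacobi sum in \cite[\S9.9]{IR} gives $\tau(\chi)^2=-\chi(-1)p\sqrt P$. Since $x$ is odd and $P\equiv y^2\bmod x$, quadratic reciprocity gives $\chi(2x)^2=\res2P=\chi(-1)$. So $g(p)^2=-p/|p|$.

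If $p$ is inert, then it is a negative rational integer. The substitution $x\mapsto-\bar x$ shows that $g(p)$ is real, so $g(p)^2=1=-p/|p|$.
\end{proof}

\subsection{Sums over Multiples}

For $a$ squarefree, set
\[
D_a(w)=\sum_{a\mid n}\Psi(n)g(n)Nn^{-w},\qquad
K_a(w)=\Psi(a)g(a)\,\psi\bigl(w,a^2,\Psi\,\epsilon(a,\cdot)\bigr).
\]
The first is the series we need to estimate, and the second has a functional equation. To compare them we evaluate $g(a^2,c)$ for all $c$.

\begin{lemma}\label{LemmaCoefficients}
Let $a$ be squarefree. Then $g(a^2,c)=0$ unless $c=bd^3$, where $d\mid a$ and $b$ is squarefree and coprime to $a$. In that case, with $a=dq$,
\begin{equation}\label{Coefficient}
g(a^2,bd^3)=Nd\;\epsilon(d,d)\overline{g(d)}\res qd_2\cdot\epsilon(b,d)g(b)\res qb_2.
\end{equation}
\end{lemma}

\begin{proof}
If $p\nmid a$, then $g(a^2,p^j)=0$ for $j\ge2$. If $p\mid a$, then $g(a^2,p^j)$ is a complete sum of a nontrivial character for $j=1,2$. For $j\ge4$ it vanishes on summing over each residue class modulo $p$. This determines the support. From the definition, $g(d^2,d^3)=Nd\res{-1}d_4\overline{g(d)}$. By \eqref{TwistedMult},
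\[
g(a^2,bd^3)=\epsilon(b,d)\res bd_2\cdot\res ab_2g(b)\cdot\res qd_2g(d^2,d^3),
\]
and \eqref{Coefficient} follows by quadratic reciprocity.
\end{proof}

\begin{lemma}\label{LemmaMultiples}
Put $z_m=\Psi(m)^4Nm^{1-4w}$. For $a$ squarefree and $\Re w>1$,
\begin{equation}\label{Multiples}
D_a(w)=\prod_{p\mid a}(1-z_p)^{-1}\sum_{dq=a}\mu(d)z_d\,Nq^{-w}K_q(w).
\end{equation}
\end{lemma}

\begin{proof}
Multiply \eqref{Coefficient} by $g(a)=\epsilon(d,q)\res qd_2g(d)g(q)$, and use
$\epsilon(a,bd^3)=\epsilon(d,b)\epsilon(d,d)\epsilon(q,b)\epsilon(q,d)$. This gives
\[
\epsilon(a,bd^3)g(a)g(a^2,bd^3)=Nd\;g(qb).
\]
As $d$ and $b$ vary, $n=qb$ runs once over the squarefree elements. Therefore
\[
Na^{-w}K_a(w)=\sum_n\Psi(n)g(n)Nn^{-w}\prod_{p\mid a}\bigl(1_{p\mid n}+z_p1_{p\nmid n}\bigr).
\]
Now expand the product over $p\mid a$ of the identities
$(1-z_p)1_{p\mid n}=(1_{p\mid n}+z_p1_{p\nmid n})-z_p$.
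\end{proof}

One Euler product will occur both in the large sieve and in the main term. Let
\[
E_\ff(s)=\sum_a\frac{\mu(a)}{\sigma(a)Na^s}=\prod_{p\nmid\ff}\Bigl(1-\frac{Np^{-s}}{Np+1}\Bigr).
\]
The Euler product for $E_\ff(s)\zeta_{\Q(i)}(1+s)$ converges absolutely for $\Re s>-\frac12$. By the classical zero-free region, $E_\ff$ is holomorphic in a neighborhood of $\Re s\ge0$, and on that half-plane it and all its derivatives have polynomial growth. Comparing Euler factors at $s=0$ gives
\begin{equation}\label{EAtZero}
E_\ff(0)=0,\qquad E_\ff'(0)=\delta^{-1}.
\end{equation}

\section{Quadratic Large Sieve}\label{SectionSieve}

In this section there is no coprimality condition with $\ff$, and we write $E=E_{(4)}$.

\begin{theorem}\label{TheoremSieve}
For $A,B\ge\frac12$ and complex numbers $\beta_b$, with both sums over squarefree primary elements,
\[
\sum_{a\sim A}\Bigl|\sum_{b\sim B}\beta_b\res ab_2\Bigr|^2\ll(A+B)\sum_{b\sim B}|\beta_b|^2.
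\]
The implied constant is absolute.
\end{theorem}

We will find a Hermitian form in $\beta$ which is exactly diagonal, and then write it as a sum of nonnegative forms, one of which controls the left side.

\subsection{An Orthogonality Relation}

Call an integrable function $\alpha:\R\to\R$ \emph{admissible} if $\alpha(-u)=-e^u\alpha(u)$. Then $e^u\alpha(u)$ is integrable as well. Put
\[
f_\alpha(t)=\int_\R\alpha(u)\exp(-\pi te^{-u})\,du.
\]

Let $b,b'$ be squarefree and primary, with $b\equiv b'\bmod4$. Write $d=(b,b')$ and $r=bb'/d^2$. Then $r\equiv1\bmod 4$, so $\chi_r=\res\cdot r_2$ is trivial on units and defines a primitive Hecke character modulo $r$. Define
\[
\chi_{b,b'}(\fa)=\chi_r(\fa)\prod_{p\mid d}\bigl(1-1_{p\mid\fa}+Np\,1_{p^2\mid\fa}\bigr).
\]

\begin{lemma}\label{LemmaOrthogonality}
For admissible $\alpha$,
\begin{equation}\label{Orthogonality}
\sum_\fa\chi_{b,b'}(\fa)f_\alpha\Bigl(\frac{N\fa}{|bb'|}\Bigr)=-1_{b=b'}\frac{Nb}4\int_\R\alpha(u)\,du.
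\end{equation}
\end{lemma}

\begin{proof}
We have
\[
\Bigl(\frac{|bb'|}\pi\Bigr)^s\Gamma(s)\sum_\fa\frac{\chi_{b,b'}(\fa)}{N\fa^s}
=\Bigl(\frac{|r|}\pi\Bigr)^s\Gamma(s)L(s,\chi_r)\prod_{p\mid d}\bigl(Np^s-\chi_r(p)+Np^{1-s}\bigr).
\]
Quadratic Hecke characters have root number $1$, so this is invariant under $s\mapsto1-s$. It is entire if $b\ne b'$. If $b=b'$, it has simple poles at $1$ and $0$, with residues $Nb/4$ and $-Nb/4$. By Mellin inversion, the function
\[
\Theta(u)=1_{b=b'}\frac{Nb}4+\sum_\fa\chi_{b,b'}(\fa)\exp\Bigl(-\frac{\pi e^{-u}N\fa}{|bb'|}\Bigr)
\]
satisfies $\Theta(u)=e^u\Theta(-u)$. The sum of the absolute values of its terms is $O_{b,b'}(1+e^u)$. Hence $\alpha\Theta$ is an odd integrable function, and integrating it term by term gives the result.
\end{proof}

\subsection{Positivity}

For $q$ squarefree and primary, let
\[
\lambda_q(\fm)=\prod_{p\mid\fm,\ p\nmid q}\frac{Np}{Np+1},\qquad
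F_\alpha(x)=\sum_\fm\lambda_1(\fm)f_\alpha(xN\fm^2).
\]
As always, $p$ is odd. The generating series of $\lambda_q$ is
\begin{equation}\label{LambdaSeries}
\sum_\fm\frac{\lambda_q(\fm)}{N\fm^s}=\zeta_{\Q(i)}(s)E(s)\sum_{m\mid q^\infty}\frac1{\sigma(m)Nm^s}.
\end{equation}
The function $f_\alpha$ will change sign, but we only need $F_\alpha$ to be positive. The next lemma is proved in \S\ref{SectionWeight}.

\begin{lemma}\label{LemmaWeight}
There is an admissible $\alpha_0$ such that $F_{\alpha_0}$ is continuous and strictly positive on $(0,\infty)$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{TheoremSieve}]
We may assume that $\beta$ is supported on one of the two primary classes modulo $4$. Choose a generator $a$ for each squarefree ideal, primary when the ideal is odd, and write $\fa=a\fm^2$. Then
\[
\chi_{b,b'}(a\fm^2)=\prod_pC_p\bigl(v_p(b),v_p(b')\bigr),
\]
where $C_p$ is the following matrix indexed by $\{0,1\}$. If $p\nmid\fm$, then $C_p=\xi\xi^T$ with $\xi=\bigl(1,\res ap_2\bigr)^T$. If $p\mid\fm$, then $C_p=\operatorname{diag}(1,Np)$. In the second case write
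\[
\operatorname{diag}(1,Np)=\frac{Np}{Np+1}\xi\xi^T+S_p.
\]
The matrix $S_p$ is positive semidefinite by the Cauchy--Schwarz inequality, and it does not depend on $\fm$.

Expand the product, letting $q$ be the product of the primes at which $S_p$ is chosen. Let $P_{a,q}(b,b')$ be the kernel with factor $S_p$ for $p\mid q$ and $\xi\xi^T$ for $p\nmid q$. It is positive semidefinite, and $P_{a,1}(b,b')=\res ab_2\res a{b'}_2$. Replacing $\fm$ by $q\fm$ and then using \eqref{LambdaSeries}, the left side of \eqref{Orthogonality} becomes
\begin{equation}\label{Expansion}
\sum_{a,q}P_{a,q}(b,b')\sum_\fm\lambda_q(\fm)f_\alpha\Bigl(\frac{N(aq^2\fm^2)}{|bb'|}\Bigr)
=\sum_{a,q}\sum_{m\mid q^\infty}\frac{P_{a,q}(b,b')}{\sigma(m)}F_\alpha\Bigl(\frac{N(aq^2m^2)}{|bb'|}\Bigr).
\end{equation}
These rearrangements are absolutely convergent, since at primes not dividing $bb'$ we have only written $1$ as a sum of nonnegative numbers.

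We now choose $\alpha$ so as to separate $b$ from $b'$. Put $L=A/B$ and
\[
\alpha_1(u)=\alpha_0(u-\log L)+L\alpha_0(u+\log L),\qquad \varphi(u)=e^{-u/4-u^2/2},\qquad\alpha=\alpha_1*\varphi^2.
\]
The function $\alpha_1$ is admissible, and $F_{\alpha_1}(x)=F_{\alpha_0}(x/L)+LF_{\alpha_0}(Lx)>0$. Since $\varphi(-u)^2=e^u\varphi(u)^2$, the convolution $\alpha$ is also admissible, and $\int|\alpha|\ll1+L$. With $u_b=\log Nb$, completing the square gives
\[
e^{-(u_b-u_{b'})^2/4}F_\alpha\Bigl(\frac x{|bb'|}\Bigr)=\int_\R F_{\alpha_1}(xe^{-v})\varphi(v-u_b)\varphi(v-u_{b'})\,dv.
\]

Multiply \eqref{Orthogonality} by $\beta_b\overline{\beta_{b'}}e^{-(u_b-u_{b'})^2/4}$ and sum over $b,b'$. Every triple $(a,q,m)$ in \eqref{Expansion} then contributes a nonnegative amount. Keep only $q=m=1$, primary $a\sim A$, and $|v-\log B|\le1$. In this range $F_{\alpha_1}(e^{-v}Na)\gg1$, so
\begin{equation}\label{Averaged}
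\int_{|v-\log B|\le1}\sum_{a\sim A}\Bigl|\sum_{b\sim B}\beta_b\varphi(v-u_b)\res ab_2\Bigr|^2dv\ll(A+B)\|\beta\|^2.
\end{equation}

Finally, let $\mathcal N$ be the operator norm of the matrix $\bigl(\res ab_2\bigr)$ on our ranges, attained at a unit vector $\beta'$. Take $\beta_b=\beta'_b/\varphi(\log B-u_b)$, so that $\|\beta\|\ll1$. If $|v-\log B|$ is less than a small absolute constant, then the vector $(\beta_b\varphi(v-u_b))_b$ is within $\frac12$ of $\beta'$. For such $v$ the integrand in \eqref{Averaged} is at least $\mathcal N^2/4$. Thus $\mathcal N^2\ll A+B$.
\end{proof}

\subsection{Construction of the Weight}\label{SectionWeight}

The construction uses the fact that $\zeta_{\Q(i)}(s)=\zeta(s)L(s,\chi_{-4})$ is negative for $0\le s<1$. Convolution with a function whose logarithmic derivative varies slowly acts approximately as multiplication by a Laplace transform at a real point, so this sign information is enough.

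\begin{proof}[Proof of Lemma \ref{LemmaWeight}]
Let $H(v)=\sum_\fm\lambda_1(\fm)\exp(-\pi e^vN\fm^2)$, so that $F_\alpha(e^v)=(\alpha*H)(v)$. For $\Re s>\frac12$,
\[
h(s):=\int_\R H(v)e^{sv}dv=\pi^{-s}\Gamma(s)\zeta_{\Q(i)}(2s)E(2s).
\]
By \eqref{EAtZero}, the only pole of $h$ in $\Re s\ge0$ is at $s=\frac12$. Its residue $\kappa$ is positive. We have $h(s)<0$ for $0\le s<\frac12$, and $t\mapsto h(it)$ is a Schwartz function. Moving the inversion integral to the imaginary axis shows that
\[
\Delta(v)=H(v)-\kappa e^{-v/2}
\]
is a Schwartz function. It is asymptotic to $-\kappa e^{-v/2}$ as $v\to\infty$, so it is negative beyond some $v_0>0$. For real $s\ge0$,
\begin{equation}\label{Negative}
\int_\R\Delta(v)e^{sv}dv=\begin{cases}h(s)<0&s<\frac12,\\-\infty&s\ge\frac12.\end{cases}
\end{equation}

For $T\ge1$ define
\[
\omega_T(u)=\begin{cases}(1+|u|/T)^{-2}&u\le0,\\ e^{-u^2/T}&0\le u\le T,\\ e^{T-2u}&u\ge T.\end{cases}
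\]
We claim that for some $T$ the inequality $\omega_T*\Delta\le-\omega_T/T$ holds everywhere. Otherwise there are points $u_T$ with
\[
\int_\R\Delta(v)\frac{\omega_T(u_T-v)}{\omega_T(u_T)}\,dv>-\frac1T.
\]
The slope of $\log\omega_T$ lies in $[-2,2/T]$ and varies by $O((1+|v|)/T)$ on an interval of length $|v|$. So along some sequence $T\to\infty$, the ratio in the integrand tends pointwise to $e^{sv}$ for some $s\in[0,2]$. The ratio is at most $(1+|v|)^2$ for $v\le0$, and at most $e^{2v_0}$ for $0\le v\le v_0$. Dominated convergence on $v\le v_0$ and Fatou's lemma on $v>v_0$ give $\int\Delta(v)e^{sv}dv\ge0$. This contradicts \eqref{Negative} and proves the claim.

Fix such a $T$. Put $\omega=\omega_T$ and $\omega^\dagger(u)=e^{-u}\omega(-u)$. For a large constant $U$, let
\[
\alpha_0(u)=e^{-u}\omega(U-u)-\omega(U+u).
\]
This is admissible, and $F_{\alpha_0}$ is continuous. Since $\int\omega^\dagger(u)e^{u/2}du=\int\omega(u)e^{u/2}du$, we have two expressions for it:
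\begin{align}
F_{\alpha_0}(e^v)&=e^{-U}(\omega^\dagger*H)(v-U)-(\omega*H)(v+U)\label{FirstForm}\\
&=e^{-U}(\omega^\dagger*\Delta)(v-U)-(\omega*\Delta)(v+U).\label{SecondForm}
\end{align}

From $\omega(u)\ll e^{-2u}$ we get $(\omega*H)(v)\ll e^{-2v}$, and hence $-(\omega*\Delta)(v)\gg e^{-v/2}$ for large $v$. Let $\phi(v)=(1+|v|)^{-2}$ for $v\le0$ and $\phi(v)=e^{-v/2}$ for $v\ge0$. Using the claim, and the bounds $\Delta\ll\phi$ and $\omega^\dagger(u)\ll e^{-|u|}$, we find constants $C_1,C_2>0$ with
\[
-\omega*\Delta\ge C_1\phi,\qquad|\omega^\dagger*\Delta|\le C_2\phi.
\]
Choose $y_0>0$ with $C_1>C_2(1+y_0)^{-2}$, and write $y=U-v$.

If $y\ge y_0$, then \eqref{SecondForm} is at least $C_1\phi(2U-y)-C_2e^{-U}(1+y)^{-2}$. For $y\le2U$ this is positive because $\phi(2U-y)\ge e^{-U}$. For $y>2U$ it is positive once $C_1>C_2e^{-U}$, because $\phi(2U-y)\ge(1+y)^{-2}$.

If $y<y_0$, we use \eqref{FirstForm}. Since $H>0$ and $\omega^\dagger(u)\gg e^{-2u}$ for $u\ge0$, we have $(\omega^\dagger*H)(x)\gg e^{-2x}$ for $x\ge-y_0$. So \eqref{FirstForm} is at least $e^{-2v}(C_3e^U-C_4e^{-2U})$, with positive constants independent of $U$. This is positive for large $U$.
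\end{proof}

\section{Averages of Kubota Series}\label{SectionKubota}

\subsection{Analytic Properties}

For a twist $\Psi$ of frequency $\ell$, put
\[
L(s,\Psi^4)=\sum_c\Psi(c)^4Nc^{-s},\qquad G(w)=(2\pi)^{-3w}\prod_{j=-1}^1\Gamma\Bigl(w+\frac j4+\frac{|\ell|}2\Bigr).
\]
We quote the following facts from the theory of Eisenstein series on the fourfold cover, due to Kubota \cite{Ku} and to Kazhdan and Patterson \cite{KP}. For their translation to Dirichlet series see \cite{P2,EP}, and for explicit formulas over $\Z[i]$ see \cite{Su,DDHL}. Part (3) is the Hecke relation for the theta coefficients at squares, found by Suzuki \cite{Su}.

\begin{theorem}\label{TheoremKubota}
Let $\Psi$ be a twist, and let $\nu$ range over elements coprime to $\ff$.
\begin{enumerate}
\item[(1)] The series $\psi(w,\nu,\Psi)$ continues meromorphically to $\mathbb C$. Its only possible pole in $\Re w\ge\frac12$ is a simple pole at $\frac34$, which can occur only if $\Psi^4=1$. Away from the pole it is $O_{\nu,\Psi}((1+|w|)^{C_0})$ in this half-plane, with $C_0$ absolute.
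\item[(2)] There are finitely many twists $\Psi_j$ and functions $R_j$, independent of $\nu$, and numbers $\gamma_j(\nu)\ll1$, such that
\[
G(w)L(4w-1,\Psi^4)\psi(w,\nu,\Psi)=N\nu^{\frac12-w}G(1-w)L(3-4w,\overline\Psi{}^4)\sum_j\gamma_j(\nu)R_j(w)\psi(1-w,\nu,\Psi_j).
\]
Each $R_j$ is a Laurent polynomial in the quantities $N\mathfrak p^{-w}$ for $\mathfrak p\mid\ff$, divided by a product of factors $1-\theta N\mathfrak p^{4w-3}$ with $|\theta|\le1$.
\item[(3)] For $a$ squarefree, the residue of $K_a(w)$ at $w=\frac34$ is $\rho(\Psi)Na^{-1/4}$.
\end{enumerate}
\end{theorem}

If $\Psi^4=1$, then $z_p=Np^{-2}$ at $w=\frac34$. So part (3) and Lemma \ref{LemmaMultiples} give, for every twist,
\begin{equation}\label{Residue}
\operatorname*{Res}_{w=3/4}D_a(w)=\rho(\Psi)\prod_{p\mid a}\frac{Np^{-1}-Np^{-2}}{1-Np^{-2}}=\frac{\rho(\Psi)}{\sigma(a)}.
\end{equation}

Since conventions vary, we indicate where these normalizations come from. The denominators in (2) are the Euler factors of $L(3-4w,\overline\Psi{}^4)$ at the primes dividing $\ff$. They are the only denominators because the local intertwining operator becomes holomorphic after division by $L_{\mathfrak p}(4w-2,\Psi^4)$. For \eqref{Residue}, the condition $p\mid n$ restricts the spherical section at $p$ to the small Iwahori cell. The theta representation has a single Iwahori-fixed line, and at $w=\frac34$ the intertwining integral gives the small and big cells the masses $Np^{-1}$ and $1$. The small cell therefore carries the proportion $(Np+1)^{-1}$ of the residue.

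\subsection{Estimates on the Critical Line}

We estimate Fourier transforms along the critical line, because mean values at a single point would cost a power of a logarithm. Call $M(w)$ a \emph{multiplier} if it is holomorphic and $O((1+|w|)^{-C_0-2})$ on the strip $\frac38\le\Re w\le2$, and $M(\frac34)=0$. Put
\[
I_a(v;M,\Psi)=\frac1{2\pi}\int_\R M(\tfrac12+it)\,\psi(\tfrac12+it,a^2,\Psi)\,e^{itv}\,dt.
\]
For the rest of this section $a$ and $r$ are squarefree and $A\ge\frac12$.

\begin{lemma}\label{LemmaShort}
Fix a multiplier $M$ and a twist $\Psi$. Uniformly for $v\le\log A+2$,
\[
\sum_{a\sim A,\ r\mid a}|I_a(v;M,\Psi)|\ll A\,Nr^{-1/4}.
\]
\end{lemma}

\begin{proof}
Move the contour to $\Re w=2$, crossing no pole. This gives
\[
I_a(v;M,\Psi)=\sum_c\frac{\Psi(c)g(a^2,c)}{Nc^{1/2}}V(e^{-v}Nc),\qquad V(y)=\frac1{2\pi i}\int_{(2)}M(w)y^{\frac12-w}dw.
\]
Using the two edges of the strip, $V(y)\ll\min(y^{1/8},y^{-3/2})$. By Lemma \ref{LemmaCoefficients},
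\[
|I_a(v;M,\Psi)|\le\sum_{dq=a}Nd^{-1/2}\Bigl|\sum_b\beta_{d,b}\res qb_2\Bigr|,\qquad
\beta_{d,b}=1_{(b,d)=1}\frac{\Psi(b)\epsilon(b,d)g(b)}{Nb^{1/2}}V\bigl(e^{-v}N(bd^3)\bigr).
\]
Fix $d$, and split the sum over $b$ into dyadic ranges $b\sim B$. With $y=e^{-v}B\,Nd^3$ we have $B\ll yA/Nd$. Theorem \ref{TheoremSieve} and Minkowski's inequality give, for the sum over squarefree $q$,
\[
\Bigl(\sum_{q\sim A/Nd}\Bigl|\sum_b\beta_{d,b}\res qb_2\Bigr|^2\Bigr)^{1/2}
\ll\Bigl(\frac A{Nd}\Bigr)^{1/2}\sum_B(1+y)^{1/2}\min(y^{1/8},y^{-3/2})\ll\Bigl(\frac A{Nd}\Bigr)^{1/2}.
\]
The number of $a\sim A$ divisible by both $d$ and $r$ is $O(A\,N(dr)^{-1/2})$. By Cauchy--Schwarz, the contribution of $d$ is $O(A\,Nr^{-1/4}Nd^{-5/4})$. The sum over $d$ converges.
\end{proof}

To remove the restriction on $v$, we need a multiplier that cancels the $L$-function on the left of the functional equation. Let
\[
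M_0(w)=(w-\tfrac12)^{\iota}(w-\tfrac14)(w-\tfrac34)\,L(4w-1,\Psi^4)\,(w-10)^{-n_0},
\]
where $n_0$ is a large fixed integer, $\iota=1$ if $\Psi^4=1$, and $\iota=0$ otherwise. This is a multiplier. By the classical estimates for Hecke $L$-functions on the line $\Re s=1$, the function $1/M_0(\frac12+it)$ is smooth, and it and its derivatives have polynomial growth. Define
\[
J_a(v)=\frac1{2\pi}\int_\R M_0(\tfrac12+it)K_a(\tfrac12+it)e^{itv}\,dt.
\]

\begin{lemma}\label{LemmaAll}
Uniformly for all real $v_0$,
\[
\int_{v_0}^{v_0+1}\sum_{a\sim A,\ r\mid a}|J_a(v)|\,dv\ll A\,Nr^{-1/4}.
\]
\end{lemma}

\begin{proof}
Fix the class of $a$ modulo $4$. Then $\Psi'=\Psi\epsilon(a,\cdot)$ is a fixed twist with the same fourth power and frequency as $\Psi$, and $|J_a(v)|=|I_a(v;M_0,\Psi')|$. If $v_0\le\log A$, Lemma \ref{LemmaShort} applies directly.

Otherwise apply Theorem \ref{TheoremKubota}(2) to $\Psi'$ with $\nu=a^2$, and replace $w$ by $1-w$. We obtain
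\[
|J_a(v)|\ll\sum_j\bigl|I_a(2\log Na-v;M_j,\Psi_j)\bigr|,
\]
where
\[
M_j(w)=\frac{M_0(1-w)}{L(3-4w,\Psi^4)}\,\frac{G(w)}{G(1-w)}\,L(4w-1,\overline\Psi{}^4)\,R_j(1-w).
\]
The first quotient is a rational function. It vanishes at $\frac34$ and cancels the possible pole of $L(4w-1,\overline\Psi{}^4)$ at $\frac12$. The factors $G(w)/G(1-w)$ and $R_j(1-w)$ are holomorphic for $\Re w>\frac14$, with polynomial growth on our strip. So each $M_j$ is a multiplier if $n_0$ is large enough.

For $a\sim A$ and $v\in[v_0,v_0+1]$, the variable $2\log Na-v$ lies in the interval
\[
[2\log A-v_0-1,\ 2\log A-v_0+2].
\]
This interval does not depend on $a$, and its right endpoint is at most $\log A+2$. Integrating Lemma \ref{LemmaShort} over it completes the proof.
\end{proof}

\subsection{Averages over Multiples}

\begin{prop}\label{PropTypeI}
Let $V_a$ be smooth functions supported in one fixed compact subinterval of $(0,\infty)$. Suppose that $V_a^{(j)}\ll_jZ$ for all $j\ge0$, uniformly in $a$. Then
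\[
\sum_{a\sim A}\Bigl|\sum_{a\mid n}\Psi(n)g(n)V_a\Bigl(\frac{Nn}X\Bigr)-\frac{\rho(\Psi)}{\sigma(a)}\widetilde V_a(\tfrac34)X^{3/4}\Bigr|\ll Z(AX)^{1/2}.
\]
\end{prop}

\begin{proof}
By Mellin inversion and \eqref{Residue}, the difference inside the absolute value is
\[
\mathcal E_a=\frac1{2\pi}\int_\R\widetilde V_a(\tfrac12+it)X^{\frac12+it}D_a(\tfrac12+it)\,dt.
\]
On this line $|z_m|=Nm^{-1}$. Insert \eqref{Multiples} and expand $\prod_{p\mid a}(1-z_p)^{-1}=\sum_{m\mid a^\infty}z_m$. With $Y=X/N(qd^4m^4)$, we get
\[
|\mathcal E_a|\le\sum_{dq=a}\sum_{m\mid a^\infty}\frac1{N(dm)}\Bigl(\frac X{Nq}\Bigr)^{1/2}
\Bigl|\int_\R\widetilde V_a(\tfrac12+it)K_q(\tfrac12+it)Y^{it}dt\Bigr|.
\]
The function $\widetilde V_a(\frac12+it)/M_0(\frac12+it)$ and its second derivative have $L^1$ norm $O(Z)$, so its Fourier transform is $O(Z(1+|v|)^{-2})$. The last integral is therefore
\[
\ll Z\int_\R\frac{|J_q(v)|}{(1+|v-\log Y|)^2}\,dv.
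\]

Write $m=m_1m_2$, with $m_1\mid d^\infty$ and $m_2\mid q^\infty$, and fix $d,m_1,m_2$. Then $q\sim A/Nd$ runs over multiples of $\operatorname{rad}m_2$, and $\log Y$ varies by $O(1)$. Summing over $q$ with Lemma \ref{LemmaAll} gives
\[
\sum_{a\sim A}|\mathcal E_a|\ll Z(AX)^{1/2}\sum_d\frac1{Nd^{3/2}}\sum_{m_1\mid d^\infty}\frac1{Nm_1}\sum_{m_2}\frac1{Nm_2\,N(\operatorname{rad}m_2)^{1/4}}.
\]
The remaining sums are convergent Euler products.
\end{proof}

\section{Sums over Primes and Almost Primes}\label{SectionMain}

\subsection{The General Formula}

For $k\ge1$ let
\[
\Lambda^{[k]}(c)=\sum_{ab=c}\mu(a)\Bigl(\log\frac{Nb}{Na}\Bigr)^k,\qquad
Q_k(z)=\sum_{j=1}^k\binom kj2^jE_\ff^{(j)}(0)z^{k-j}.
\]
By \eqref{EAtZero}, the leading term of $Q_k$ is $2k\delta^{-1}z^{k-1}$.

\begin{theorem}\label{TheoremMain}
For every twist $\Psi$ and every $k\ge1$,
\[
\sum_c\Lambda^{[k]}(c)\Psi(c)g(c)W\Bigl(\frac{Nc}X\Bigr)
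=\Bigl(\rho(\Psi)+(-1)^k\overline{\rho(\Psi^*)}\Bigr)\int_0^\infty W\Bigl(\frac tX\Bigr)Q_k(\log t)\frac{dt}{t^{1/4}}+O_k(X^{3/4}).
\]
The implied constant depends on $W$ only through an interval containing its support and bounds for its derivatives.
\end{theorem}

\begin{proof}
We may assume that $W$ is real. Choose a smooth real function $\vartheta$ with $\vartheta(x)=0$ for $x\le-1$ and $\vartheta(x)+\vartheta(-x)=1$. Put $\Phi(x)=x^k\vartheta(x)$, so that $x^k=\Phi(x)+(-1)^k\Phi(-x)$. Define
\[
\mathcal T(\Psi)=\sum_{a,b}\mu(a)\Psi(ab)g(ab)\,\Phi\Bigl(\log\frac{Nb}{Na}\Bigr)W\Bigl(\frac{N(ab)}X\Bigr).
\]
In the part of the sum coming from $\Phi(-x)$, interchange $a$ and $b$. Since $g(ab)$ vanishes unless $ab$ is squarefree, we may then replace $\mu(b)$ by $\mu(a)\mu(ab)$. By Lemma \ref{LemmaMobius}, the sum in the theorem equals
\begin{equation}\label{TwoHalves}
\mathcal T(\Psi)+(-1)^k\overline{\mathcal T(\Psi^*)}.
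\end{equation}

We have
\[
\mathcal T(\Psi)=\sum_a\mu(a)\sum_{a\mid n}\Psi(n)g(n)V_a\Bigl(\frac{Nn}X\Bigr),\qquad
V_a(t)=W(t)\,\Phi\Bigl(\log\frac{Xt}{Na^2}\Bigr).
\]
Here $V_a=0$ unless $Na\ll X^{1/2}$. For $a\sim A$, Proposition \ref{PropTypeI} applies with $Z=(1+|\log(X/A^2)|)^k$. Summed over dyadic $A\ll X^{1/2}$, the errors are
\[
\ll X^{3/4}\sum_A\Bigl(\frac{A^2}X\Bigr)^{1/4}\Bigl(1+\Bigl|\log\frac X{A^2}\Bigr|\Bigr)^k\ll X^{3/4}.
\]
Thus
\[
\mathcal T(\Psi)=\rho(\Psi)\int_0^\infty W\Bigl(\frac tX\Bigr)\sum_a\frac{\mu(a)}{\sigma(a)}\Phi(\log t-2\log Na)\frac{dt}{t^{1/4}}+O(X^{3/4}).
\]

It remains to evaluate the inner sum. The transform $\widehat\Phi(s)=\int\Phi(x)e^{-sx}dx$ is $k!\,s^{-k-1}$ plus an entire function. It decays rapidly in vertical strips, since $\Phi^{(k+1)}$ has compact support. For real $z$,
\[
\sum_a\frac{\mu(a)}{\sigma(a)}\Phi(z-2\log Na)=\frac1{2\pi i}\int_{(1)}\widehat\Phi(s)E_\ff(2s)e^{sz}\,ds.
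\]
Move the contour to the imaginary axis, with a small indentation to the left of $0$. The residue at $0$ is $Q_k(z)$, and the remaining integral is $O(1)$ for $z$ bounded below. Substituting into \eqref{TwoHalves} gives the theorem.
\end{proof}

\subsection{One, Two and Three Primes}

For squarefree $c$ we have
\[
\sum_{ab=c}\mu(a)(Nb/Na)^z=\prod_{p\mid c}2\sinh(z\log Np).
\]
Comparing Taylor coefficients gives the following identities on squarefree elements:
\begin{equation}\label{Taylor}
\Lambda^{[1]}=2\Lambda,\qquad\Lambda^{[2]}=4\,\Lambda*\Lambda,\qquad\Lambda^{[3]}=2\Lambda\cdot(\log N)^2+8\,\Lambda*\Lambda*\Lambda.
\end{equation}

\begin{theorem}\label{TheoremPrimes}
For every twist $\Psi$,
\[
\sum_p\Psi(p)g(p)W(Np/X)\ll\frac{X^{3/4}}{\log X}.
\]
\end{theorem}

\begin{proof}
We may assume that $X$ is large. Apply Theorem \ref{TheoremMain} with $k=1$ to the function $W(t)\log X/\log(Xt)$, whose derivatives are bounded independently of $X$. The polynomial $Q_1$ is constant, so the right side is $O(X^{3/4})$. By \eqref{Taylor}, the left side is $2\log X$ times the sum in the statement.
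\end{proof}

\begin{theorem}\label{TheoremTwoPrimes}
For every twist $\Psi$ of frequency $0$,
\[
\sum_{p_1,p_2}\Psi(p_1p_2)g(p_1p_2)\log Np_1\log Np_2\;W\Bigl(\frac{N(p_1p_2)}{X}\Bigr)
=\frac{\rho(\Psi)}{\delta}\widetilde W(\tfrac34)X^{3/4}\log X+O(X^{3/4}).
\]
\end{theorem}

\begin{proof}
The twist $\Psi^*$ has frequency $-1$, so $\rho(\Psi^*)=0$. Apply Theorem \ref{TheoremMain} with $k=2$, using \eqref{Taylor} and $Q_2(z)=4\delta^{-1}z+O(1)$.
\end{proof}

In the same way, the case $k=3$ gives, for twists of frequency $0$,
\begin{equation}\label{ThreePrimes}
\begin{split}
\sum_c\bigl(\Lambda(c)(\log Nc)^2&+4(\Lambda*\Lambda*\Lambda)(c)\bigr)\Psi(c)g(c)W(Nc/X)\\
&=\frac{3\rho(\Psi)}\delta\widetilde W(\tfrac34)X^{3/4}(\log X)^2+O(X^{3/4}\log X).
\end{split}
\end{equation}
Primes and products of three primes together thus have the bias that Patterson's heuristic predicts. Conjecture \eqref{Conjecture} is the assertion that the primes contribute exactly one third of it.

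\end{document}
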